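\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\SpinC}{\mathrm{Spin}^c}
\newcommand{\spinc}{\mathfrak s}
\newcommand{\lk}{\mathrm{lk}}
\newcommand{\mK}{\overline K}
\newcommand{\Ded}{\mathbf s}
\newcommand{\Orb}{\mathcal O}
\newcommand{\Cen}{\mathcal C}
\newcommand{\HFred}{HF_{\mathrm{red}}}

\title{Knot Floer homology and chirally cosmetic surgeries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $K$ be a non-trivial knot in the three-sphere. We find all pairs of distinct slopes of the same sign for which the surgeries on $K$ are homeomorphic: they occur only for the $(2,n)$ torus knots. This replaces the $L$-space alternative in a theorem of Ozsv\'ath and Szab\'o by an explicit list. The proof combines the rational surgery formula with quasimorphisms built from a pseudo-Anosov flow. We also study slopes of opposite signs, and show that the $(2,n)$ torus knots are the only non-trivial positive knots with cosmetic surgeries.
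\end{abstract}

\maketitle

\section{Introduction}

The rational surgery formula of Ozsv\'ath and Szab\'o~\cite{RatSurg} computes the Heegaard Floer homology of a Dehn surgery $S^3_r(K)$ from the knot Floer complex of $K$. One of its principal applications is to {\em cosmetic} surgeries, that is, to pairs of distinct slopes with $S^3_r(K)\cong \pm S^3_{r'}(K)$. Here $\cong$ denotes orientation-preserving homeomorphism. The pair is {\em purely} cosmetic if the sign is $+$, and {\em chirally} cosmetic if it is $-$. Theorem~1.5 of~\cite{RatSurg} says that if cosmetic slopes have the same sign, then $S^3_r(K)$ is an $L$-space. This alternative does occur: Mathieu~\cite{Mathieu} found that the slopes $9$ and $9/2$ are chirally cosmetic for the trefoil.

The aim of this paper is to bring that application of the surgery formula to its final form, by determining exactly when the $L$-space alternative occurs. After reflecting $K$, we may take both slopes to be positive.

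\begin{theorem}
\label{thm:Main}
Let $K\subset S^3$ be a non-trivial knot, and let $r>r'>0$ be rational numbers. Then $S^3_r(K)\cong\pm S^3_{r'}(K)$ if and only if $K$ is the positive torus knot $T_{2,n}$ for some odd $n\geq 3$, and
$$r=\frac{2n^2m}{nm-1},\qquad r'=\frac{2n^2m}{nm+1}$$
for some odd $m\geq 1$.
\end{theorem}

The case of torus knots is known; see~\cite{Rong} and Corollary~A.2 of~\cite{IIS}. What is new is that no other knot occurs. Wu~\cite{Wu} showed that the homeomorphism must reverse orientation. Ichihara, Ito and Saito~\cite{IIS, IIS2} found constraints on chirally cosmetic surgeries, Ito~\cite{ItoCable} excluded many cables, and Futer, Purcell and Schleimer~\cite{FPS} treated hyperbolic knots with at most $15$ crossings. It was conjectured~\cite{ItoCable, IIS2} that only amphicheiral knots and $(2,n)$ torus knots have chirally cosmetic surgeries. Ren~\cite{Ren} recently disproved this, by examples with slopes $\pm 1/q$. Theorem~\ref{thm:Main} proves the conjecture for slopes of the same sign.

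The proof has two parts. First, a comparison of correction terms shows that the slopes are as stated and that $K$ has the Alexander polynomial of $T_{2,n}$. Knot Floer homology detects $T_{2,3}$ and $T_{2,5}$~\cite{Ghiggini, FRW}, but to our knowledge this is open for larger $n$, so a second argument is needed. The comparison also computes the linking number of the cores of the two surgeries. If $K$ is hyperbolic, each core is a singular orbit of a pseudo-Anosov flow, and we show that this linking number is incompatible with the genus of $K$.

\subsection{Slopes with opposite signs}

Ni and Wu~\cite{NiWu} proved that purely cosmetic slopes on a non-trivial knot satisfy $r'=-r$, and that $\tau(K)=0$ for such a knot. After further reductions~\cite{Hanselman, DLM}, a proof that there are no such pairs has been announced in~\cite{OpenAI}; we do not use it. In view of Ren's examples, the natural statement to hope for is that every cosmetic pair outside Theorem~\ref{thm:Main} and its mirror image has $r'=-r$. We do not prove this in full, but we confine the possible exceptions as follows.

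Let $\mK$ denote the mirror of $K$, let $\nu^+$ be the concordance invariant of Hom and Wu~\cite{HomWu}, and define $t_i(K)$ by
$$\Delta_K(T)=1+(T-2+T^{-1})\sum_{i\in\Z}t_i(K)\,T^i .$$

\begin{theorem}
\label{thm:Opposite}
Let $K$ be a non-trivial knot with $S^3_{p/q}(K)\cong -S^3_{-p/q'}(K)$, where $p,q,q'>0$ and $q\neq q'$. Then:
\begin{enumerate}
\item $t_i(K)\geq 0$ for all $i$, and $\Delta_K$ has degree $g(K)$;
\item $q\geq 2$ and $q'\geq 2$;
\item $\nu^+(K)>0$ and $\nu^+(\mK)>0$.
\end{enumerate}
\end{theorem}

\begin{cor}
\label{cor:Classes}
Let $r,r'\in\Q$ be cosmetic slopes on a non-trivial knot $K$ which is not a $(2,n)$ torus knot. If $r$ is an integer, or if $K$ is quasi-alternating, then $r'=-r$. Moreover, $K$ is neither a positive knot nor a quasi-alternating knot with non-zero signature.
\end{cor}

Slopes of opposite signs were excluded for $L$-space knots by Varvarezos~\cite{Varvarezos}, and the corollary was proved for positive two-bridge knots by Ito~\cite{ItoTwoBridge}.

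\subsection{Organization}

Section~\ref{sec:Prelim} collects the consequences of the surgery formula that we need, and proves a lower bound on the slopes. In Section~\ref{sec:Compare}, a homeomorphism between two surgeries is converted into a combinatorial identity. We solve this identity for slopes of the same sign in Section~\ref{sec:Solve}. The quasimorphisms are constructed in Section~\ref{sec:Flows}, and Theorem~\ref{thm:Main} is proved in Section~\ref{sec:Proof}. Section~\ref{sec:Opposite} deals with opposite signs.

\section{Preliminaries}
\label{sec:Prelim}

Floer homology is taken with coefficients in $\Z/2\Z$, and slopes are written in lowest terms. We let $L(p,q)$ denote $p/q$ surgery on the unknot. For an integer or residue $\sigma$, we write $\|\sigma\|$ for its distance from $p\Z$.

\subsection{Correction terms}

Let $p,q>0$. The group $H_1(S^3_{p/q}(K))\cong\Z/p\Z$, written multiplicatively, is generated by the meridian $\mu$ of $K$, and also by the core $c$ of the surgery. We orient $c$ so that $\mu=c^q$. The linking form satisfies $\lk(\mu,c)=\pm1/p$, with a universal sign. The surgery formula labels the $\SpinC$ structures affinely by $i\in\Z/p\Z$, in such a way that $\mu$ acts by adding $q$. Thus $c$ acts by adding $1$.

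The knot Floer complex determines integers $V_s\geq 0$ for $s\geq 0$, with $V_s-V_{s+1}\in\{0,1\}$, and $\nu^+(K)$ is the least $s$ with $V_s=0$. Ni and Wu~\cite{NiWu} deduced from the surgery formula that, for $0\leq i<p$,
\begin{equation}
\label{eq:NiWu}
d(S^3_{p/q}(K),i)=d(L(p,q),i)-2\max\left(V_{\lfloor i/q\rfloor},V_{|\lfloor (i-p)/q\rfloor|}\right).
\end{equation}
By Proposition~4.8 of~\cite{AbsGraded}, we have $4d(L(p,1),i)=(p-2i)^2/p-1$, and for $p>q$ and $0\leq i<p$,
\begin{equation}
\label{eq:Lens}
d(L(p,q),i+q)-d(L(p,q),i)=\frac{2i+1-p}{p}.
\end{equation}

It is convenient to record the $V_s$ in the symmetric polynomial
$$\Delta^+_K(T)=1+(T-2+T^{-1})\sum_{s\in\Z}V_{|s|}T^s ,$$
which has degree $\nu^+(K)$. Put $e_j=V_{j-1}-V_j$ for $j>0$, and $e_j=1-e_{1-j}$ for $j\leq 0$. Then
\begin{equation}
\label{eq:Steps}
\Delta^+_K(T)=\sum_j(e_j-e_{j+1})T^j ,
\end{equation}
where $e_j\in\{0,1\}$, with $e_j=1$ for $j\ll0$ and $e_j=0$ for $j\gg0$.

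\subsection{$L$-space knots}
\label{subsec:LSpace}

Let $K$ be a non-trivial {\em $L$-space knot}, that is, a knot with a positive $L$-space surgery, and let $g$ be its genus. We use the following facts.
\begin{itemize}
\item $\Delta^+_K=\Delta_K$ and $\nu^+(K)=\tau(K)=g$~\cite{NoteLens, GenusBounds}. In particular, $\mK$ is not an $L$-space knot.
\item $K$ is fibered, and it is the trefoil if $g=1$~\cite{Ghiggini, Ni}.
\item If $K$ is a satellite, then every companion is an $L$-space knot, and the pattern is a closed braid; see~\cite{HRW} and Section~7 of~\cite{BakerMotegi}. In particular, the winding number is at least two.
\item If $K$ is hyperbolic, then the suspension flow of its monodromy has degeneracy slope $b/1$, where $b$ is the number of boundary prongs and $2\leq b\leq 4g-2$. This follows from~\cite{GabaiOertel, HKM}; see Section~3 of~\cite{SchmalianSivek}.
\end{itemize}

\subsection{A bound on the slope}

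The next lemma is a variant of Greene's genus bound~\cite{GreeneCabling}. The gluing of lattices in its proof follows~\cite{GreeneMutation}.

\begin{lemma}
\label{lemma:Slope}
Let $Y=S^3_{p/q}(K)$, where $p>0$, $q\geq 2$ and $\nu=\nu^+(K)>0$. Let $Z$ be a rational homology sphere which bounds a simply connected, positive-definite four-manifold. Suppose there is an affine bijection $\phi\colon\SpinC(Y)\to\SpinC(Z)$ with $d(Z,\phi(\spinc))=-d(Y,\spinc)$. Then $p/q>2\nu+2$. Moreover, $p/q>2\nu+3$ if $\nu\geq2$, and $p/q>2\nu+4$ if $\nu\geq4$.
\end{lemma}

\begin{proof}
Expand $p/q$ as a negative continued fraction, with first term $a=\lceil p/q\rceil$. This presents $Y$ as the boundary of a simply connected, positive-definite four-manifold $W$ containing the trace of $a$ surgery on $K$. Let $\Lambda$ be its intersection lattice and $v\in\Lambda$ the generator coming from that trace, so $v^2=a$. Since $q\geq2$, the next generator pairs with $v$ to give $\pm1$. Let $\Lambda'$ be the lattice of the four-manifold bounded by $Z$, and let $N$ be the rank of $\Lambda\oplus\Lambda'$.

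Consider the pairs $\zeta=(\xi,\xi')$ of characteristic covectors whose restrictions to $Y$ and $Z$ correspond under $\phi$. They form a coset of $2L$, where $L$ contains $\Lambda\oplus\Lambda'$ with index $p$. Thus $L$ has determinant one. By~\cite{AbsGraded}, the number $\xi^2-\mathrm{rk}\,\Lambda-4d(Y,\xi|_Y)$ is a non-negative multiple of $8$, and likewise for $\xi'$. Adding, we find that $\zeta^2-N$ is a non-negative multiple of $8$.

Comparing $\zeta$ with $\zeta+2x$ gives $\zeta\cdot x+x^2\in2\Z$ for all $x\in L$. By polarization, $L$ is integral, and the $\zeta$ are exactly its characteristic vectors. Elkies' theorem~\cite{Elkies} says that a positive-definite unimodular lattice with no characteristic vector of square less than its rank is $\Z^N$. So we can write $v=(\sigma_1,\dots,\sigma_N)$ with all $\sigma_i\geq0$.

Take $\zeta=(1,\dots,1)$, and put $\ell=\zeta\cdot v=\sum\sigma_i$ and $t=(a-\ell)/2\geq0$. Equation~\eqref{eq:NiWu} gives $4d(S^3_a(K),\xi)=\ell^2/a-1-8V_t$. The rest of $W$ is a positive-definite cobordism from $S^3_a(K)$ to $Y$, so the inequality of~\cite{AbsGraded} yields
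$$4d(Y,\xi|_Y)\leq \xi^2-\mathrm{rk}\,\Lambda-8V_t .$$
Adding the inequality for $Z$ gives $8V_t\leq\zeta^2-N=0$. Hence
$$2\nu\leq a-\ell=\sum\sigma_i(\sigma_i-1).$$
So some $\sigma_i\geq2$, and since $v$ is primitive, another entry is non-zero. It follows that $2\nu\leq(\ell-1)(\ell-2)$. Thus $\ell\geq3$, with $\ell\geq4$ if $\nu\geq2$ and $\ell\geq5$ if $\nu\geq4$. Finally, $p/q>a-1\geq2\nu+\ell-1$.
\end{proof}

\section{Comparing two surgeries}
\label{sec:Compare}

In this section, $K$ and $K'$ are knots with $\nu=\nu^+(K)$ and $\nu'=\nu^+(K')$, and $r=p/q$ and $r'=p/q'$ are slopes with
$$r>\max(2\nu,1),\qquad r'>\max(2\nu',1),\qquad p>\max(4\nu,4\nu',2).$$
We suppose that $S^3_{r'}(K')\cong\eta\, S^3_r(K)$, where $\eta=\pm1$, and identify the two first homology groups with a single group $H$.

Orient $K'$ so that $c'=\mu^w$ with $0<w<p/2$. The integer $w$ is prime to $p$, and $\lk(c,c')=\pm w/p$. Computing this linking number in the second manifold shows that $c=(\mu')^{\eta w}$. Therefore $\mu'=\mu^{wq'}$ and $\mu=(\mu')^{\eta wq}$, and
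\begin{equation}
\label{eq:Linking}
w^2qq'\equiv\eta\pmod p .
\end{equation}

Let $\Gamma=\Z+\frac{w+1}{2}$, and define $F\colon\Gamma\to\Z$ by
$$\sum_{x\in\Gamma}F(x)T^x=\Delta^+_K(T)\cdot\frac{T^{w/2}-T^{-w/2}}{T^{1/2}-T^{-1/2}} .$$
Let $\Omega$ be the support of $F$, and let $R=\nu+\frac{w-1}{2}$, so that $2R<p$. Define $F'$ and $\Omega'$ from $K'$ in the same way. By Equation~\eqref{eq:Steps}, $F(x)=e_{x-(w-1)/2}-e_{x+(w+1)/2}$. This gives the following properties.
\begin{itemize}
\item[(F1)] $F$ is even, its values sum to $w$, $\Omega\subset[-R,R]$, and $F(\pm R)=1$.
\item[(F2)] $F(x)=1$ for $|x|\leq R-2\nu$. We call these points the {\em central run}.
\item[(F3)] On each residue class modulo $w$, the non-zero values of $F$ are, in order, $+1,-1,\dots,+1$.
\end{itemize}

We regard $F$ also as a function on $\Gamma/p\Z$, and we will use the following observation.
\begin{itemize}
\item[(F4)] If a progression modulo $p$ with step $\sigma$ lies in $\Omega$, and $\|\sigma\|<p-2R$, then it is an arithmetic progression of real numbers in $[-R,R]$, with step $\pm\|\sigma\|$.
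\end{itemize}

The identity below is a form of the classical comparison of Reidemeister torsions; compare~\cite{Rasmussen}.

\begin{prop}
\label{prop:Identity}
Define permutations $\alpha$ and $\beta$ of $\Gamma/p\Z$ by requiring that $wqx-\alpha(x)$ and $wq'x-\beta(x)$ lie in $p\Gamma$. Then $F'\circ\alpha=F$ and $F\circ\beta=F'$.
\end{prop}

\begin{proof}
Let $\mathbf d=\sum_i d(S^3_r(K),i)\,c^i\in\Q[H]$, and let $\Sigma\in\Z[H]$ be the sum of the elements of $H$. Since $r>2\nu$, at most one of the two terms in the maximum in Equation~\eqref{eq:NiWu} is non-zero. So the knot contributes $-2(1+c+\dots+c^{q-1})\sum_sV_{|s|}\mu^s$ to $\mathbf d$. Together with Equation~\eqref{eq:Lens}, this gives
$$(1-c)(1-\mu)\,\mathbf d=\tfrac{2}{p}\Sigma-2\mu\,\Delta^+_K(\mu).$$
The same holds for $K'$, and $\mathbf d$ and $\mathbf d'$ agree up to sign and multiplication by an element of $H$. If $h$ generates $H$, then $1-h$ is invertible in $\Q[H]/(\Sigma)$. Using $c'=\mu^w$ and $c=(\mu')^{\eta w}$, we obtain
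$$\Delta^+_K(\mu)(1+\dots+\mu^{w-1})=\pm h\,\Delta^+_{K'}(\mu')(1+\dots+(\mu')^{w-1})+j\Sigma$$
for some $h\in H$ and $j\in\Z$. Summing coefficients gives $w=\pm w+jp$, so the sign is $+$ and $j=0$.

Thus $F\circ\beta_0=F'$ for some affine permutation $\beta_0$ of $\Gamma/p\Z$ with slope $wq'$. The function $F$ has no non-trivial period, since its sum is prime to $p$. As $F$ and $F'$ are even, it follows that $\beta_0$ commutes with $x\mapsto-x$.

If $w$ is odd, then $\beta_0(0)$ is $0$ or $p/2$. By (F3) and symmetry, $F'(0)\neq0$, so $\beta_0(0)\in\Omega$ and hence $\beta_0(0)=0$. If $w$ is even, then $p$ is odd, and $\beta_0$ fixes $p/2$, the only fixed point of the reflection. In both cases $\beta_0=\beta$. The statement for $\alpha$ follows by exchanging the two knots and using evenness.
\end{proof}

For $x\in\Omega$ we take $\alpha(x)$ to be the representative in $\Omega'$, and write
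$$wqx=k(x)\,p+\alpha(x),\qquad k(x)\in\Gamma .$$
The next lemma determines $k(x)$ for small $x$. It holds equally with the roles of the two surgeries exchanged.

\begin{lemma}
\label{lemma:Clusters}
\begin{enumerate}
\item For every $k\in\Gamma$, there are $x\in\Omega$ and $j\in\Z$ with $k=k(x)+jw$. Equivalently, $wq(x+jr)=kp+\alpha(x)$.
\item If $x\in\Omega$ and $0<x<r-R$, then
$$2k(x)=F(x)+\sum_{|y|<x}F(y).$$
\end{enumerate}
\end{lemma}

\begin{proof}
Give the pair $(x,j)\in\Omega\times\Z$ the position $x+jr$ and the weight $F(x)$. We have $wq(x+jr)=kp+z$, where $k=k(x)+jw$ and $z=\alpha(x)$. Since $|z|<p/2$, the order of the positions is the lexicographic order on $(k,z)$. Call the pairs with a given $k$ a {\em cluster}.

The residue of $wqx$ modulo $w$ is independent of $x$, and $p$ is prime to $w$. Hence the $z$ occurring in a cluster are exactly the elements of $\Omega'$ in one residue class modulo $w$. By (F3) for $F'$, the weights in each cluster are $+1,-1,\dots,+1$. In particular, no cluster is empty, which proves (1).

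It also follows that the total weight between a point of cluster $k_1$ and a later point of cluster $k_2$, with the two endpoints counted by halves, is $k_2-k_1$. Apply this to $(-x,0)$ and $(x,0)$, which lie in the clusters $-k(x)$ and $k(x)$. If $x<r-R$, then every pair between them has $j=0$. This proves (2).
\end{proof}

\section{The Alexander polynomial and the slopes}
\label{sec:Solve}

\begin{theorem}
\label{thm:Numerical}
Let $K$ be an $L$-space knot of genus $g\geq2$, and suppose that $S^3_{p/q'}(K)\cong-S^3_{p/q}(K)$, where $p>0$ and $0<q<q'$. Put $n=2g+1$. Then $\Delta_K=\Delta_{T_{2,n}}$, and for some odd $m\geq1$,
$$p=n^2m,\qquad q=\frac{nm-1}{2},\qquad q'=\frac{nm+1}{2},\qquad w=2 .$$
\end{theorem}

The proof follows three lemmas, in which the hypotheses of the theorem are in force. Lemma~\ref{lemma:Slope}, applied to the slope $r'=p/q'$ with $Z=S^3_{p/q}(K)$, gives
\begin{equation}
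\label{eq:SlopeBound}
r'>2g+3,\qquad\text{and}\qquad r'>2g+4\quad\text{if } g\geq4 .
\end{equation}
So Section~\ref{sec:Compare} applies, with $F'=F$ and $\eta=-1$. Write
$$X=2R=2g-1+w .$$
The main point is to show that $X<r'$.

\begin{lemma}
\label{lemma:Integral}
If $q=1$, then $w\leq2$.
\end{lemma}

\begin{proof}
Here $r=p>2R$, so Lemma~\ref{lemma:Clusters} gives $2k(R)=w-1$. Since $\alpha(R)\geq-R$, we get $(w+1)X\geq(w-1)p$. Now $2g-1<r'-4\leq p/2-4$, so $X<p/2+w-4$. Therefore $(w+1)(w-4)>(w-3)p/2$. For $w\geq3$ this is impossible, because $p/2>w$.
\end{proof}

\begin{lemma}
\label{lemma:Run}
If $q\geq2$, then $w\leq2g+2$.
\end{lemma}

\begin{proof}
Suppose not. Then the central run is $\Gamma\cap[-\rho,\rho]$, where $\rho=R-2g\geq1$, and $X=2\rho+4g$. Put $\gamma=p-X$. Since $w<p/2$, Inequality~\eqref{eq:SlopeBound} gives
$$\gamma>p/2-r'+4\geq4 .$$
The affine permutation $\beta^{-1}\alpha$ preserves $F$ and commutes with reflection. Its slope $u$ satisfies $q'u\equiv q\pmod p$. It carries the central run to a progression in $\Omega$ with $2\rho$ steps of size $u$.

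We first show that $q/q'$ is not $1/2$ or $2/3$. In these cases $p$ is odd, so $\Gamma/p\Z$ is identified with $\Z/p\Z$ by inverting $2$, and $\beta^{-1}\alpha$ becomes multiplication by $u$. If $w$ is odd, then the class $1$ lies in the central run, while the classes $1/2$ and $3/2$ are represented within $3/2$ of $p/2$, and so lie outside $\Omega$. If $w$ is even, these roles are reversed. Either way $F(1)\neq F(1/2)=F(3/2)$, which excludes $u=1/2$ and $u=2/3$. In particular, $q'\geq4$.

Suppose that $\|u\|<\gamma$. Since $q'\|u\|\equiv\pm q$ and $q'>q$, we have $\|u\|\geq(p-q)/q'>2g+2$. By (F4), $2\rho(2g+2)<2\rho+4g$. This contradicts $\rho\geq1$.

So $\|u\|\geq\gamma$. Put $\sigma=\|2u\|=p-2\|u\|$, so that $\sigma<2r'-8$. Since $q'\sigma\equiv\pm2q$, the number $q'\sigma$ is $2q$, $p-2q$ or $p+2q$. The first would force $q'=2q$, so $|\sigma-r'|<2$. As $p\geq4r'$, we have $\sigma<\gamma$. Thus (F4) applies to alternate terms of the progression, and gives
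$$(\rho-\tfrac12)(2g+1)<2\rho+4g .$$
Since $g\geq2$, this means that $\rho<7/2$. On the other hand,
$$X\geq p-\|u\|=\frac{p+\sigma}{2}>\frac52r'-1 ,$$
so $\rho>\frac54r'-\frac12-2g>\frac g2+\frac{13}{4}>4$. This is a contradiction.
\end{proof}

\begin{lemma}
\label{lemma:NoWrap}
We have $X<r'$.
\end{lemma}

\begin{proof}
Suppose that $X\geq r'$. Then $w\geq5$ by Inequality~\eqref{eq:SlopeBound}. The two preceding lemmas give $q'\geq3$ and $w\leq2g+2$. In particular, $w<r'$ and $X\leq4g+1<2r'$.

Call a positive $k\in\Gamma$ {\em inner} if $kp+R<wq'(r'-R)$. For an inner $k$, Lemma~\ref{lemma:Clusters}(1) for the slope $r'$ provides a point $x+jr'$ in the interval $(0,r'-R)$, and this forces $j=0$. The formula in Lemma~\ref{lemma:Clusters}(2) is the same for both slopes, so
$$wq'x=kp+\beta(x),\qquad wqx=kp+\alpha(x).$$
Eliminating $x$ gives $(q'-q)kp\leq(q+q')R<q'X$. Thus every inner $k$ satisfies $k<X/r'$.

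If $w$ is odd, there is no inner $k$ at all. For otherwise, the least positive $x\in\Omega$ satisfies $x<r'-R$. The point $y=\beta^{-1}\alpha(x)\in\Omega$ has $q'y\equiv qx\pmod p$ and $|q'y-qx|<q'(R+x)<p$. Hence $y=qx/q'$, contradicting the choice of $x$.

If $k$ is not inner, then $2kr'+X/q'\geq w(2r'-X)$. By Inequality~\eqref{eq:SlopeBound}, we have $X<r'+w-\ell$ for $\ell=4$, and also for $\ell=5$ when $g\geq4$. Therefore
\begin{equation}
\label{eq:NotInner}
r'(w-2k)<w(w-\ell)+X/3 .
\end{equation}

Suppose that $w$ is odd, or that $X\leq3r'/2$. Then one of $k=1$ and $k=3/2$ lies in $\Gamma$ and is not inner. Since $X/3<r'$, Inequality~\eqref{eq:NotInner} gives $r'(w-4)<w(w-4)$. This contradicts $w<r'$.

So $w$ is even and $X>3r'/2$. Then $4g+1>3g+9/2$, so $g\geq4$ and $r'>2g+4\geq12$. Hence $w>X-r'+5>11$. Now $k=5/2$ is not inner, and $w>X-r'>X/3$, so Inequality~\eqref{eq:NotInner} gives $(r'-w)(w-5)<w$. Since $r'-w>2$, this means that $w<10$, a contradiction.
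\end{proof}

\noindent{\bf Proof of Theorem~\ref{thm:Numerical}.}
By Lemma~\ref{lemma:NoWrap}, we can apply Lemma~\ref{lemma:Clusters}(2) to $x=R$ for both slopes:
$$wqR=\frac{w-1}{2}\,p+\alpha(R),\qquad wq'R=\frac{w-1}{2}\,p+\beta(R).$$
If $w=1$, the second equation gives $q'R\leq R$, which is false. Subtracting the two equations gives $w(q'-q)R\leq2R$. Hence $w=2$, $q'=q+1$ and $\alpha(R)=-R$. Now $2R=n$, and the first equation reads $p=(2q+1)n$. Equation~\eqref{eq:Linking} says that $p$ divides $(2q+1)^2$. So $2q+1=nm$ with $m$ odd, and $p=n^2m$.

For any $x\in\Omega$, we have
$$\beta(x)\equiv2(q+1)x-p/2=x+(2q+1)(x-R)\pmod p .$$
If $|x|<R$, it follows that $\beta(x)-x$ is a non-zero multiple of $2q+1\geq n$. This is impossible, as $|\beta(x)-x|<2R=n$. So $\Omega=\{\pm R\}$, and
$$\Delta_K(T)=\frac{T^{n/2}+T^{-n/2}}{T^{1/2}+T^{-1/2}}=\Delta_{T_{2,n}}(T).$$
\qed

\section{Linking with a singular orbit}
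\label{sec:Flows}

The purpose of this section is to prove the following result, which is independent of Floer homology.

\begin{prop}
\label{prop:Linking}
Let $Y$ be a rational homology sphere with a pseudo-Anosov flow, and let $c$ be a closed orbit with $P\geq3$ prongs. Suppose that $x\in\pi_1(Y)$ is not conjugate to a power of $c$, and that $x^p$ is a product of $g\geq1$ commutators, where $p>12g$. Then $\lk(x,c)\in\Q/\Z$ lies within
$$\frac{4g}{p(P-2)}$$
of $0$ or of $1/2$.
\end{prop}

We extend the linking number with $c$ to a family of quasimorphisms on $\pi_1(Y)$, and bound these as in~\cite{Bavard}. The construction was suggested by the work of Boyer, Gordon and Hu~\cite{BGH}, who obtain new circle actions by changing the cyclic order of the prongs at a singular orbit.

\subsection{Turning numbers}

We recall the structure of the orbit space $\Orb$ of the flow lifted to $\widetilde Y$; see~\cite{FenleyMosher}. It is a plane, $\widetilde Y\cong\Orb\times\R$, and $\pi_1(Y)$ acts on $\Orb$ preserving orientation. It carries invariant stable and unstable singular foliations with properly embedded leaves. A stable leaf and an unstable leaf meet at most once. A point with non-trivial stabilizer is a lift of a closed orbit, which generates the stabilizer, and each leaf contains at most one such point.

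The lifts of $c$ form a closed, discrete set $\Cen\subset\Orb$. The stable leaf $\ell_v$ through $v\in\Cen$ consists of $P$ rays, and divides $\Orb$ into $P$ open {\em sectors}. The leaves $\ell_v$ are pairwise disjoint. Call a point {\em generic} if it lies on none of them; generic points are dense.

For a path $\gamma$ in $\Orb-\Cen$ with generic endpoints, let $\tau_v(\gamma)\in\Z$ be its algebraic intersection number with the rays of $\ell_v$, co-oriented counterclockwise around $v$. This is additive under concatenation. It is divisible by $P$ exactly when the endpoints lie in the same sector of $v$. For a loop, it is $P$ times the winding number around $v$.

\begin{lemma}
\label{lemma:Median}
Three generic points lie in three distinct sectors of $v$ for at most one $v\in\Cen$. For each path $\gamma$, we have $|\tau_v(\gamma)|\leq1$ for all but finitely many $v$.
\end{lemma}

\begin{proof}
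Suppose that $v$ separates the three points, and that $v'\neq v$. Then $\ell_{v'}$ lies in one sector $S$ of $v$. The set $\Orb-S$ is connected and misses $\ell_{v'}$, so it lies in one sector of $v'$. It contains at least two of the points, so $v'$ does not separate them.

A standard small neighborhood of a point of $\Orb-\Cen$ meets each $\ell_v$ in at most one arc. So after a small homotopy, we can subdivide $\gamma$ at generic points into finitely many paths with $|\tau_v|\leq1$ for all $v$. If $|\tau_v(\gamma)|\geq2$, then three of the division points lie in distinct sectors of $v$. By the first statement, this happens for only finitely many $v$.
\end{proof}

\subsection{The quasimorphisms}

Call $f\colon\Z\to\R$ {\em admissible} if it is odd, $f(1)=0$, and $f(j+P)=f(j)+1$ for all $j$. Such a function is specified by arbitrary values $f(j)$ for $2\leq j<P/2$; if $P$ is even, then $f(P/2)=1/2$. Let
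$$D_f=\max_{a,b}|f(a+b)-f(a)-f(b)|,\qquad \Phi_f(\gamma)=\sum_{v\in\Cen}f(\tau_v(\gamma)).$$
The sum is finite by Lemma~\ref{lemma:Median}. The expression $f(a+b)-f(a)-f(b)$ vanishes if $P$ divides any of $a$, $b$ or $a+b$. So the same lemma gives
\begin{equation}
\label{eq:Defect}
|\Phi_f(\gamma_1\gamma_2)-\Phi_f(\gamma_1)-\Phi_f(\gamma_2)|\leq D_f .
\end{equation}

Choose a basepoint in $Y$ whose lifts are generic. For a based loop $\gamma$ in $Y-c$, let $\bar\gamma$ be the projection to $\Orb$ of a lift, and put
$$\varphi_f(\gamma)=\Phi_f(\bar\gamma)-\lk(\gamma,c).$$
Here the linking number is rational, and $\Orb$ is oriented so that a positive meridian of $c$ turns counterclockwise.

This depends only on the class of $\gamma$ in $\pi_1(Y)$. Indeed, replacing $\gamma$ by a loop homotopic to it in $Y$ changes each $\tau_v$ by $P\omega_v$, where $\omega_v$ is a winding number. So $\Phi_f$ changes by $\sum\omega_v$. This sum is the intersection number of the homotopy with $c$, which is also the change in $\lk(\gamma,c)$.

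By Inequality~\eqref{eq:Defect}, $\varphi_f$ is a quasimorphism with defect at most $D_f$, and $\varphi_f(x^{-1})=-\varphi_f(x)$. Its homogenization
$$\widehat\varphi_f(x)=\lim_{i\to\infty}\varphi_f(x^i)/i$$
satisfies $|\widehat\varphi_f-\varphi_f|\leq D_f$. It depends only on the free homotopy class of $x$, and not on the basepoint, since conjugation by a fixed path changes $\Phi_f$ by at most $2D_f$. If $x^p$ is a product of $g$ commutators, then $|\varphi_f(x^p)|\leq(4g-1)D_f$, and so
\begin{equation}
\label{eq:Commutators}
p\,|\widehat\varphi_f(x)|\leq4gD_f .
\end{equation}

\begin{lemma}
\label{lemma:Rational}
Suppose that $x$ is not conjugate to a power of $c$. Then there are a loop $\gamma$ freely homotopic to $x$ and integers $m_j$, all but finitely many zero, such that for every admissible $f$,
$$\widehat\varphi_f(x)=\sum_jm_jf(j)-\lk(\gamma,c).$$
\end{lemma}

\begin{proof}
If $x$ fixes a point of $\Orb$, then it is represented by a multiple $\gamma$ of a closed orbit other than $c$. We put the basepoint on this orbit. Then $\bar\gamma$ is constant, and we can take all $m_j=0$.

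Suppose that $x$ has no fixed point. We use Brouwer's lemma, in the following form (see Proposition~1.3 of~\cite{Franks}): if $\delta$ is an arc or a point with $x\delta\cap\delta=\emptyset$, then $x^i\delta\cap\delta=\emptyset$ for all $i\neq0$. Let $\gamma$ be any based loop in $Y-c$ representing $x$, let $o_0$ be the initial point of $\bar\gamma$, and let $o_i=x^io_0$.

Fix $v\in\Cen$. We claim that the sector of $v$ containing $o_i$ differs from the one containing $o_{i+1}$ for at most two values of $i$, and that if there are two, they are consecutive. Let $S_\pm$ be the sector of $v$ containing $\ell_{x^{\pm1}v}$. The connected set $\Orb-S_+$ contains $\ell_v$ and misses $\ell_{xv}$, so
$$\Orb-S_+\subset xS_- .$$
Thus $o_i\notin S_+$ implies $o_{i-1}\in S_-$. If $S_+\neq S_-$, then by induction all earlier points lie in $S_-$ too, and the claim follows. If $S_+=S_-$, then the arcwise connected set $B=\Orb-S_+$ is disjoint from $xB$. By Brouwer's lemma, $B$ contains $o_i$ for at most one $i$, and again the claim follows.

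Let $\Phi_i=\Phi_f(\overline{\gamma^i})$. For $i\geq2$, let $a_v$, $b_v$ and $c_v$ be the values of $\tau_v$ on the parts of $\overline{\gamma^{i+1}}$ from $o_0$ to $o_1$, from $o_1$ to $o_i$, and from $o_i$ to $o_{i+1}$. By equivariance,
$$\Phi_{i+1}-2\Phi_i+\Phi_{i-1}=\sum_v\bigl(f(a_v+b_v+c_v)-f(a_v+b_v)-f(b_v+c_v)+f(b_v)\bigr).$$
By the claim, $P$ divides $a_v$ or $c_v$, so every term vanishes. Hence $\lim\Phi_i/i=\Phi_2-\Phi_1$. This is an integer combination of values of $f$, with coefficients independent of $f$.
\end{proof}

\noindent{\bf Proof of Proposition~\ref{prop:Linking}.}
Using admissibility, we rewrite the formula of Lemma~\ref{lemma:Rational} as
$$\widehat\varphi_f(x)=\sum_{2\leq j<P/2}m_jf(j)+\frac{m_0}{2}-\lk(\gamma,c),$$
with new integers $m_j$. Increasing one value $f(j)$ by $t>0$ changes this by $tm_j$, and increases $D_f$ by at most $3t$. Letting $t\to\infty$ in Inequality~\eqref{eq:Commutators} gives $p|m_j|\leq12g$. So $m_j=0$ for all $j\geq2$.

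Now take $f(j)=(j-1)/(P-2)$ for $1\leq j\leq P-1$. This function is admissible, with $D_f=1/(P-2)$. Inequality~\eqref{eq:Commutators} becomes
$$\left|\frac{m_0}{2}-\lk(\gamma,c)\right|\leq\frac{4g}{p(P-2)} .$$
\qed

\section{The proof of Theorem~\ref{thm:Main}}
\label{sec:Proof}

The theorem holds for torus knots by Corollary~A.2 of~\cite{IIS}. So it suffices to show that a non-trivial knot $K$ with cosmetic slopes $r>r'>0$ is a torus knot.

By homology, $r=p/q$ and $r'=p/q'$ with $q<q'$. The homeomorphism reverses orientation by~\cite{Wu}, and $K$ is an $L$-space knot by Theorem~1.5 of~\cite{RatSurg}. If $K$ has genus one, it is the trefoil. We therefore assume that $g\geq2$, so that Theorem~\ref{thm:Numerical} applies. We identify $Y=S^3_r(K)$ with $-S^3_{r'}(K)$, and regard both cores $c$ and $c'$ as knots in $Y$. It remains to exclude hyperbolic knots and satellites.

\subsection{Hyperbolic knots}

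Suppose that $K$ is hyperbolic, with degeneracy slope $b\leq4g-2=2(n-2)$. Then
$$p-bq>p-bq'\geq n^2m-(n-2)(nm+1)\geq n+2=2g+3 .$$
By Fried's construction~\cite{Fried}, the suspension flow extends over each of the two fillings. So $Y$ has a pseudo-Anosov flow in which $c$ is an orbit with $p-bq$ prongs, and another in which $c'$ is an orbit with $p-bq'$ prongs.

The Seifert longitude is homotopic in the filling torus to $c^{\pm p}$, so $c^p$ is a product of $g$ commutators. The same holds for $(c')^p$. Moreover, $p\geq(2g+1)^2>12g$, and $\lk(c,c')=\pm2/p$ since $w=2$. For $P\geq2g+3$ we have
$$\frac{4g}{p(P-2)}<\frac2p<\frac14 ,$$
so the conclusion of Proposition~\ref{prop:Linking} fails for both flows. Consequently, $c'$ is conjugate to some $c^i$, and $c$ is conjugate to some $(c')^j$.

The closed orbit $c$ has infinite order, and it is conjugate to $c^{ij}$. In the fundamental group of an orientable three-manifold, this implies that $ij=\pm1$~\cite{Shalen}. So $c'=c^{\pm1}$ in homology. But $c'=\mu^2=c^{nm-1}$, and $1<nm-1<p-1$. This is a contradiction.

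\subsection{Satellite knots}

Suppose that $K$ is a satellite. Let $J$ be any companion, with winding number $a$. By Subsection~\ref{subsec:LSpace}, $a\geq2$ and $\Delta_J\neq1$. The polynomial $\Delta_J(T^a)$ divides $\Delta_K(T)$, whose roots all satisfy $T^n=-1$. So $a$ divides $n$, and hence $p$. In particular, $a\geq3$. Since $g\geq a\,g(J)\geq3$, we also have $q\geq3$.

We check that the JSJ tori of both surgeries are those of the exterior of $K$. As $K$ has no companion with winding number one, the outermost JSJ piece $M_0$ is hyperbolic or a cable space.

If $M_0$ is hyperbolic, its meridional filling has compressible boundary, because $S^3$ contains no incompressible torus. A filling at distance at least three from such a slope contains no essential sphere, disk, annulus or torus, by~\cite{Scharlemann}, \cite{YQWu}, \cite{GordonWu} and~\cite{GordonLueckeTor} respectively. So both of our fillings of $M_0$ are hyperbolic.

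If $M_0$ is a cable space with winding number $a$ and cabling slope $ab$, then its $p/q$ filling is Seifert fibered over the disk, with singular fibers of orders $a$ and $|p-abq|$. The second order is a non-zero multiple of $a$. The regular fiber on the remaining boundary torus is unchanged, and the same holds for $q'$. In both cases, the JSJ tori are as claimed.

Choose a JSJ torus of $S^3_{r'}(K)$. It bounds the exterior $M_{J'}$ of a companion $J'$. After an isotopy, the homeomorphism carries it to a JSJ torus of $S^3_r(K)$, which has the exterior $M_J$ of a companion on one side and the core $c$ on the other. The image of $H_1(M_{J'})$ in $H_1(Y)$ is a proper subgroup, since the winding number is a non-trivial divisor of $p$. As $c$ generates $H_1(Y)$, the homeomorphism must carry $M_{J'}$ onto $M_J$, reversing orientation.

By the Gordon--Luecke theorem~\cite{GordonLuecke}, $J'$ is the mirror of $J$. This is impossible, since both are non-trivial $L$-space knots. The proof of Theorem~\ref{thm:Main} is complete.
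\qed

\section{Slopes with opposite signs}
\label{sec:Opposite}

We now suppose that $K$ is non-trivial and that $S^3_{p/q}(K)\cong-S^3_{-p/q'}(K)=S^3_{p/q'}(\mK)$, with $p,q,q'>0$. Reflecting $K$ exchanges $q$ and $q'$.

Let $\Ded(q,p)$ denote the Dedekind sum. We use the formulas
$$\sum_id(L(p,q),i)=p\,\Ded(q,p),\qquad \lambda(S^3_{p/q}(K))=\frac{q}{2p}\Delta_K''(1)-\frac12\Ded(q,p),$$
where $\lambda$ is the Casson--Walker invariant; see~\cite{BoyerLines, NiWu}. The second gives
\begin{equation}
\label{eq:CassonWalker}
p\bigl(\Ded(q,p)-\Ded(q',p)\bigr)=(q-q')\,\Delta_K''(1).
\end{equation}

We follow the notation of~\cite{RatSurg} for the surgery formula. Thus $HF^+(S^3_{p/q}(K))$ is the homology of the cone of a map $D\colon\mathbb A^+\to\mathbb B^+$, assembled from maps $v_s,h_s\colon A^+_s\to B^+$. Each $A^+_s$ occurs $|q|$ times in total. We grade all groups modulo two so that their towers are even. The following count is in the spirit of~\cite{Wu, NiWu}.

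\begin{lemma}
\label{lemma:Parity}
If $q\neq q'$, then $H_*(A^+_s)$ is supported in even grading for all $s$.
\end{lemma}

\begin{proof}
Let $o=\sum_s\dim H_{\mathrm{odd}}(A^+_s)$. The group $H_*(B^+)$ is a tower, and $v_s$ and $h_s$ are onto in homology and vanish on the odd part. For a positive slope, $D_*$ is onto, so $HF^+=\ker D_*$. Hence the odd part of $\HFred(S^3_{p/q}(K))$ has dimension $qo$.

For a negative slope, the truncated cone has one more copy of $B^+$ than it has summands $A^+_s$, in each $\SpinC$ structure. So the cokernel of $D_*$ is a non-zero quotient of a sum of towers, and it is therefore the tower in $HF^+$. Thus $\HFred=\ker D_*$, with its parity reversed. Hence the even part of $\HFred(S^3_{-p/q'}(K))$ has dimension $q'o$.

Reversing the orientation of a rational homology sphere exchanges the even and odd parts of $\HFred$. So $qo=q'o$, and $o=0$.
\end{proof}

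\noindent{\bf Proof of Theorem~\ref{thm:Opposite}.}
For $s\geq0$, the kernel of $v_s$ is the subquotient $C\{i<0,\ j\geq s\}$ of the knot complex. It has Euler characteristic $t_s(K)$, and for $s=g-1$ its homology is $\widehat{HFK}(K,g)\neq0$~\cite{GenusBounds}. Since $v_s$ is onto in homology, the homology of this kernel injects into $H_*(A^+_s)$, and so it is even by Lemma~\ref{lemma:Parity}. Thus $t_s\geq0$ and $t_{g-1}>0$, which proves (1).

It follows that $\Delta''_K(1)=2\sum_it_i>0$. By Equation~\eqref{eq:CassonWalker}, $\Ded(q,p)-\Ded(q',p)$ is non-zero and has the sign of $q-q'$. The Cauchy--Schwarz inequality gives $\Ded(q,p)\leq\Ded(1,p)$ for every $q$, so the smaller denominator is not $1$. This proves (2).

For (3), suppose after reflecting that $\nu^+(\mK)=0$. Summing Equation~\eqref{eq:NiWu} for both surgeries shows that $\Ded(q,p)\geq\Ded(q',p)$, with equality if $\nu^+(K)=0$. Hence $\nu=\nu^+(K)>0$ and $q>q'\geq2$. Lemma~\ref{lemma:Slope}, with $Z=-L(p,q')$, gives
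\begin{equation}
\label{eq:Large}
p>(2\nu+2)q .
\end{equation}
So Section~\ref{sec:Compare} applies with $K'=\mK$. Here $F'$ is the indicator function of the $w$ points with $|z|\leq(w-1)/2$. By Proposition~\ref{prop:Identity}, $\Omega$ is a progression modulo $p$ with $w$ terms and step $wq'$. It contains $\pm R$, so $w\geq2$.

Write $wq'z=k'(z)p+\beta(z)$ for $z\in\Omega'$. By Lemma~\ref{lemma:Clusters}(1), the $k'(z)$ represent all $w$ residue classes of $\Gamma$, so one of them has absolute value at least $(w-1)/2$. This gives $(w-1)p\leq w(w-1)q'+2R$, and so $p\leq wq'+2\nu+1$. If $w\leq2\nu+1$, then $p\leq(2\nu+1)q$, contrary to Inequality~\eqref{eq:Large}. So $w\geq2\nu+2$, and the central run has at least two points.

Put $\sigma=\|wq'\|$ and $\gamma=p-2R$. If $\sigma<\gamma$, then by (F4), $\Omega$ is an arithmetic progression containing two consecutive points. Then $2R=w-1$, contradicting $\nu>0$. So $\gamma\leq\sigma\leq p/2$.

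Take the $\gamma-1$ points of $\Gamma$ strictly between $R$ and $p-R$, and translate them by $\sigma$. Modulo $p$, they become consecutive points of $[-R,R]$. At most one of these lies in $\Omega$, because only one $x\in\Omega$ has $x-\sigma\notin\Omega$. So they cannot extend across the central run. There are $2R+1-w=2\nu$ points of $\Gamma\cap[-R,R]$ outside $\Omega$, with $\nu$ on each side of the run. Hence $\gamma-2\leq\nu$, that is, $p\leq w+3\nu+1$. Since $w<p/2$, we get $p<6\nu+2$. This contradicts Inequality~\eqref{eq:Large}, as $q\geq3$.
\qed

\medskip
\noindent{\bf Proof of Corollary~\ref{cor:Classes}.}
For a quasi-alternating knot, $\nu^+(K)=\max(0,\tau(K))$, where $-2\tau(K)$ is the signature~\cite{HomWu}. For a non-trivial positive knot, $\nu^+(K)\geq\tau(K)=g(K)>0$~\cite{Livingston, HomWu}. Also $\nu^+(\mK)=0$, by the crossing change inequality of~\cite{BCG}, since $K$ is unknotted by changing positive crossings. So in both classes, at least one of $\nu^+(K)$ and $\nu^+(\mK)$ vanishes. Exactly one vanishes when $\tau(K)\neq0$.

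If the surgeries are purely cosmetic, then $r'=-r$ and $\tau(K)=0$ by~\cite{NiWu}, and we are done. Otherwise the slopes have opposite signs by Theorem~\ref{thm:Main}. If $r$ is an integer, or $K$ belongs to one of the two classes, then Theorem~\ref{thm:Opposite} gives $r'=-r$. In that case $S^3_{|r|}(K)\cong S^3_{|r|}(\mK)$. Summing Equation~\eqref{eq:NiWu} shows that $\nu^+(K)=0$ if and only if $\nu^+(\mK)=0$. This excludes positive knots, and quasi-alternating knots with non-zero signature.
\qed

\end{document}
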